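\documentclass[reqno,10pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{que}[thm]{Question}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Zz}{\mathbb{Z}}
\newcommand{\Hh}{\mathbb{H}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\T}{\mathsf{T}}
\newcommand{\II}{\mathrm{I\!I}}
\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\ov}{ov}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Prob}{Prob}

\title{Nearly geodesic cube complexes and geometrically finite groups}
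\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that a cubulated group which is hyperbolic relative to virtually abelian subgroups is isomorphic to a geometrically finite group of isometries of a real hyperbolic space, with cusps given by the peripheral subgroups. The cube complex is developed as a discrete nearly geodesic immersion whose flats lie in horospheres, and the second fundamental form is provided by a periodic percolation on the walls. As an application, a group acting geometrically and virtually specially on a cube complex is Kleinian if and only if it does not contain $F_2\times\Zz$, and every limit group is a geometrically finite Kleinian group.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction.}

Call a group \emph{Kleinian} if it is isomorphic to a discrete subgroup of $\Isom(\Hh^n)$ for some $n$. In such a group the centralizer of an element of infinite order is virtually abelian, so there is no subgroup $F_2\times\Zz$. For fundamental groups of compact Haken $3$-manifolds, Thurston's hyperbolization theorem shows that obstructions of this elementary kind are the only ones. The subgroups $\Zz^2$ that remain become cusps.

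\medskip

In higher dimension it is not known which groups are Kleinian, see the survey \cite{Kap08}. The natural substitutes for Haken manifolds are the special cube complexes of Haglund and Wise \cite{HW08}. We say that a group is \emph{cubulated} if it acts geometrically, that is properly and cocompactly, on a CAT(0) cube complex. Wise asked whether cubulated hyperbolic groups are convex cocompact in real hyperbolic spaces \cite[Problem 13.53]{Wis14}. The full analogue of Thurston's theorem has to allow cusps.

\begin{que}\label{que}
Which cubulated groups are Kleinian? In particular, can isolated flats in a cube complex always be realized as cusps?
\end{que}

The earlier realization theorems that we know of concern word hyperbolic groups. Kapovich treated even-sided polygons of finite groups \cite{Kap05}, and Desgroseilliers and Haglund treated uniform lattices of certain polygonal complexes \cite{DH13}. Douba, Fl\'echelles, Weisman and Zhu proved that cubulated hyperbolic groups admit Anosov representations in higher rank \cite{DFWZ}. If one gives up equivariance there are the embedding theorems of Bonk and Schramm \cite{BS00} and, in the presence of cusps, of Mackay and Sisto \cite{MS24}.

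\subsection{Cube complexes and cusps.}

In this paper we answer the second part of Question \ref{que} for cusps of any rank, and the first part for virtually special actions.

\begin{thm}[Theorem \ref{thm:main}]\label{thm:intro}
Let $\Gamma$ be a cubulated group which is hyperbolic relative to a finite collection $\cP$ of infinite virtually abelian subgroups. For some $n$ there is a faithful representation $\rho:\Gamma\to\Isom(\Hh^n)$ with discrete and geometrically finite image, whose maximal parabolic subgroups are the images of the conjugates of the members of $\cP$.
\end{thm}

No passage to a finite index subgroup is needed, and the peripheral subgroups may have rank one. The collection $\cP$ may also be empty, which is the situation of Wise's problem, but our subject is the cusps and most of the construction is designed for them. We obtain no useful bound on $n$.

\subsection{Nearly geodesic cube complexes.}

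Epstein studied immersions in hyperbolic space whose second fundamental form satisfies $\|\II\|<1$ \cite{Eps}. Davalo expressed this condition as a convexity property of Busemann functions $b$ along the immersion \cite{Dav}. In his argument the functions $f=e^{\lambda b}$ satisfy $f''\geq\epsilon f$ along intrinsic geodesics, and this local inequality forces the immersion to be a quasi-isometric embedding. We use this mechanism for the vertices of a cube complex $X$.

\medskip

We attach to each wall $W$ a vector $f_W$ in a Euclidean space. It plays the role of $\II(v,v)$ for the direction $v$ dual to $W$. Squares are flat, so the Gauss equation reads
\begin{equation}\label{eq:gauss}
\langle f_W,f_{W'}\rangle=1\quad\text{whenever $W$ and $W'$ cross.}
\end{equation}
An equivariant solution integrates to a representation. Equation \eqref{eq:gauss} rules out Epstein's bound pointwise, but the bound can still hold for the averages of the $f_W$ along geodesics. Along a flat we need the borderline case of a horosphere, and we need it exactly: in every direction of the flat the $f_W$ must average to one and the same unit vector. In a finite quotient of $\Gamma$ these conditions may far outnumber the walls.

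\medskip

We meet them with a random periodic set of \emph{open} walls, which has density exactly $1/p$ in every direction of every flat. The open walls and the flats are grouped into convex \emph{clusters}, and $\langle f_W,f_{W'}\rangle$ is $p^2$ times the probability that $W$ and $W'$ are open and in the same cluster. The outcome is the following form of the inequality $f''\geq \epsilon f$.

\begin{thm}[Theorem \ref{thm:convex}]
There is an equivariant map $u$ from the vertices of $X$ to some $\Hh^n$ with the following property. Every geodesic of $X$ can be subdivided so that the images $y_0,\dots,y_l$ of the subdivision points satisfy, for every Busemann function $b$ and $0<i<l$,
$$\frac{e^{b(y_{i-1})}}{\cosh d(y_{i-1},y_i)}+\frac{e^{b(y_{i+1})}}{\cosh d(y_i,y_{i+1})}\geq\frac{e^{b(y_i)}}{16},$$
where both denominators are at least $10^4$. Each piece of the subdivision is a union of boundedly many segments that have bounded length or lie in a flat.
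\end{thm}

Several ingredients come from elsewhere. Attaching commuting transformations to crossing walls is the idea of \cite{HW08}. The resulting deformation is a form of bending \cite{JM87}, and for a tree it is close to the embeddings of \cite{BIM05}. Invariant measures on colourings of walls appear in Agol's work \cite{Ago13}. Our random walls are defined by height functions in the style of \cite{BB97} and by linear hashing \cite{CW79}, and the positivity of connection probabilities is classical in percolation theory. Section \ref{sec:clusters} is a uniform cubical version of the combination theorems of \cite{Git99,BC08,MP09}, and uses Wise's idea of superconvexity \cite{Wis21}.

\subsection{Applications.}

\begin{cor}[Corollary \ref{cor:special}]
Let $\Gamma$ act geometrically and virtually specially on a CAT(0) cube complex, for instance a right-angled Coxeter group. Then $\Gamma$ is Kleinian if and only if it does not contain $F_2\times\Zz$, and in this case it is isomorphic to a geometrically finite group.
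\end{cor}

\begin{cor}[Corollary \ref{cor:limit}]
Every limit group is isomorphic to a geometrically finite subgroup of $\Isom(\Hh^n)$ for some $n$.
\end{cor}

\section{Cube complexes with isolated flats.}

In this section we fix notations and recall the results that we use. Until Section \ref{sec:appl}, $\Gamma$ and $\cP$ are as in Theorem \ref{thm:intro}, and $\Gamma$ acts geometrically on a CAT(0) cube complex $X$ of dimension $\nu$.

\subsection{Walls and convex subcomplexes.}

Distances are combinatorial and geodesics are edge paths. A geodesic crosses each wall at most once. We write $N(W)$ for the carrier of a wall $W$. A wall \emph{crosses} a subcomplex if it separates two of its vertices. References for the following facts are \cite{HW08,CFI16}.

\medskip

Let $A$ be a convex subcomplex. Each vertex $x$ has a nearest point in $A$, its \emph{gate}, and the walls separating $x$ from its gate are those separating $x$ from $A$. The gate lies in every convex subcomplex that contains $x$ and meets $A$. A geodesic whose endpoints are within $r$ of $A$ crosses at most $2r$ walls that do not cross $A$. The \emph{$r$-thickening} of $A$ is obtained by adding, $r$ times, all cubes that meet the subcomplex. It is convex and lies between the $r$-neighborhood and the $\nu r$-neighborhood of $A$.

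\medskip

The \emph{overlap} $\ov(A,B)$ of two convex subcomplexes is the supremum of the number of walls that cross $A$, $B$ and one geodesic. Replacing $A$ by its $r$-thickening increases it by at most $2\nu r$. A \emph{rectangle} is an isometrically embedded product of two segments. If $\ov(A,B)\geq\ell$, there is a rectangle $[0,\ell]\times[0,d(A,B)]$ with one side of length $\ell$ in $A$ and the opposite side in $B$. We call it a \emph{bridge}.

\subsection{Flats.}

Every full relatively quasiconvex subgroup of $\Gamma$, and in particular every member of $\cP$, acts cocompactly on a convex subcomplex \cite{SW15}. Choose such a subcomplex for each member of $\cP$, and let $\cZ^0$ be the family of all their translates. By relative hyperbolicity there is $D_0$ such that distinct members of $\cZ^0$ have overlap at most $D_0$, and every rectangle with both sides of length at least $D_0$ lies in the $D_0$-neighborhood of a member, see \cite{DS05} and \cite[Section 8]{Gen19}.

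Let $\cZ$ be the family of $(D_0+1)$-thickenings of the members of $\cZ^0$. We call its members \emph{flats}. Their stabilizers $P_Z$ are the conjugates of the members of $\cP$.

\begin{lem}\label{lem:flats}
There is $D\geq1$ such that:
\begin{itemize}
\item[(Z1)] distinct flats have overlap at most $D$, and a vertex lies in at most $D$ flats;
\item[(Z2)] a rectangle with both sides of length at least $D$ lies in a flat;
\item[(Z3)] a wall $U$ with $\ov(N(U),Z)>D$ crosses the flat $Z$.
\end{itemize}
\end{lem}

\begin{proof}
Only (Z3) needs an argument. Let $Z$ be the thickening of $Z^0$. For $D$ large we have $\ov(N(U),Z^0)>3D_0$. If $d(N(U),Z^0)>D_0$, a bridge lies in the $D_0$-neighborhood of a member of $\cZ^0$. This member has overlap more than $D_0$ with $Z^0$, so it is $Z^0$, which is absurd. Hence $d(N(U),Z^0)\leq D_0$ and $Z$ contains an edge dual to $U$.
\end{proof}

For a wall $W$ let $C_W$ be the $(D+1)$-thickening of $N(W)$, and let $r_0=\nu(D+1)$. A set of walls is \emph{$L$-separated} if $d(C_W,C_{W'})>L$ for any two of its elements.

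\begin{lem}\label{lem:carrier}
If $\ov(N(U),C_W)>D+2r_0$, then $U$ crosses $C_W$ or a flat that meets $C_W$.
\end{lem}

\begin{proof}
We have $\ov(N(U),N(W))>D$. If $d(N(U),N(W))\leq D$ then $U$ crosses $C_W$. Otherwise a bridge of length $D+1$ lies in a flat $Z$. This flat meets $N(W)$, and $U$ crosses it by (Z3).
\end{proof}

\subsection{Finite index subgroups.}

\begin{thm}[\cite{GM22}, \cite{OR23} and its appendix]\label{thm:sep}
The action of $\Gamma$ on $X$ is virtually special. If two subgroups $H$ and $H'$ act cocompactly on convex subcomplexes, then $H$ and $HH'$ are closed in the profinite topology of $\Gamma$.
\end{thm}

\begin{lem}\label{lem:sep}
Let $H$ and $H'$ act cocompactly on convex subcomplexes $A$ and $A'$, and let $r\geq0$. There is a finite index normal subgroup of $\Gamma$ in which every element $\gamma$ with $d(A,\gamma A')\leq r$ belongs to $HH'$.
\end{lem}

\begin{proof}
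The set of $g\in\Gamma$ with $d(A,gA')\leq r$ is a finite union of double cosets $HgH'$. Each is closed, so some finite index normal subgroup avoids those that do not contain the identity.
\end{proof}

By Theorem \ref{thm:sep} we can fix a torsion-free finite index normal subgroup $\Gamma_0$ that preserves a co-orientation of the walls, maps no wall to a wall crossing it, and is such that all the groups $A_Z=P_Z\cap\Gamma_0$ are abelian. Let $k_0$ bound the number of $A_Z$-orbits of walls crossing a flat $Z$. Such an orbit is a \emph{ladder} of $Z$ if its positive half-spaces form a bi-infinite nested sequence. The group $A_Z$ then acts on it transitively by translations.

\begin{lem}\label{lem:ladder}
If a geodesic crosses three walls of such an orbit, the orbit is a ladder.
\end{lem}

\begin{proof}
Two of the three positive half-spaces are nested, say $\gamma H\subsetneq H$ with $\gamma\in A_Z$. As $A_Z$ is abelian, the same inclusion holds for every positive half-space $H'$ of the orbit. For a vertex $x$ and $j$ large we then have $\gamma^jx\in H'$ and $\gamma^{-j}x\notin H'$. So any two of these half-spaces meet, and so do their complements. Their walls do not cross, hence they are nested. Finally only finitely many walls separate two given ones.
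\end{proof}

\section{Clusters of walls.}\label{sec:clusters}

In this section we group the flats and a sparse set of walls into convex subcomplexes. The constants must not depend on how sparse the walls are.

\subsection{Adding one family of walls.}

\begin{defn}
An indexed family $\cY$ of convex subcomplexes is \emph{$q$-isolated} if distinct members have overlap at most $q$, if every wall $U$ with $\ov(N(U),Y)>q$ crosses the member $Y$, and if every flat lies in a member.
\end{defn}

For instance $\cZ$ is $D$-isolated. Given a set of walls $\cF$, we say that $W\in\cF$ and $Y\in\cY$ are \emph{adjacent} if $C_W$ meets $Y$. For a component $\Lambda$ of this bipartite graph, let $K_\Lambda$ be the convex hull of all the $Y$ and $C_W$ for $Y,W\in\Lambda$.

\begin{lem}\label{lem:glue}
For every $q\geq D$ there is $q'\geq q$ such that, if $\cY$ is $q$-isolated and $\cF$ is $q'$-separated, then the family $(K_\Lambda)$ is $q'$-isolated and:
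\begin{itemize}
\item[(a)] a vertex of $K_\Lambda$ lies in some $Y\in\Lambda$ or within $q'$ of some $C_W$ with $W\in\Lambda$;
\item[(b)] a path in $K_\Lambda$ that starts in $Y\in\Lambda$, and stays at distance more than $q'$ from $C_W$ for all $W$ adjacent to $Y$, is contained in $Y$. It meets no other member of $\cY$ in $\Lambda$, and no $C_W$ with $W\in\Lambda$.
\end{itemize}
\end{lem}

\begin{proof}
Set $q_1=2q\nu$, $q_2=q_1+\nu$, $\ell=3q+2q_2+2r_0+3$ and $q'=\ell+2q_2+D$.

\medskip

\emph{Stars.} Let $\St(W)$ be the convex hull of $C_W$ and of the members adjacent to $W$. We claim that a vertex $v\in\St(W)$ with $d(v,C_W)>q_1$ lies in one of these members. By Dilworth's theorem there is a nested sequence of more than $2q$ walls separating $v$ from $C_W$. Since $v$ is in the hull, the one closest to $v$ crosses a member $Y$ adjacent to $W$. Hence they all cross $Y$.

Suppose that a wall $U$ separates $v$ from $Y$. On the side of $U$ containing $v$ there is a vertex $w$ of $C_W$, or of another member $Y'$ adjacent to $W$. A wall of the sequence that separates $w$ from $C_W$ crosses both $Y$ and $Y'$, so there are at most $q$ of those. Each of the other walls of the sequence crosses $U$, as shown by $v$, $w$ and two vertices of $Y$. Thus $\ov(N(U),Y)>q$ and $U$ crosses $Y$. This contradiction proves the claim.

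The member containing $v$ is unique, and it is the same for two neighboring such vertices, since otherwise at least $q_1>q$ of the walls separating $v$ from $C_W$ would cross two members. Therefore, if $d(v,C_W)>q_2$, all cubes of $\St(W)$ at $v$ lie in this member.

\medskip

\emph{Gluing.} Take the disjoint union of the $Y$ and $\St(W)$ for $Y,W\in\Lambda$, and identify $Y$ with its copy in $\St(W)$ whenever they are adjacent. We obtain a connected cube complex $\widetilde K$ with a map to $X$. Let $v$ be a vertex of $X$. At most one wall $W\in\cF$ has $d(v,C_W)\leq q_2$. For any other wall $W'$, the piece $\St(W')$ is glued at $v$ to at most one member, and adds no cube to it. So a neighborhood of a lift of $v$ is identified with a neighborhood of $v$ in $\St(W)$ or in a single member $Y$.

It follows that $\widetilde K\to X$ is a local isometry, hence an embedding with convex image \cite[II.4.14]{BH99}. This image is $K_\Lambda$. Moreover, if $v\in Y$ is at distance more than $q_2$ from $C_W$ for all $W$ adjacent to $Y$, then its lift lies only in $Y$ and in the stars of these walls, and all edges of $K_\Lambda$ at $v$ lie in $Y$. This proves (a) and (b), with $q_2$ in place of $q'$.

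\medskip

\emph{Isolation.} Let $\gamma$ be a geodesic of length $\ell$ in $K_\Lambda$. At most one wall $W\in\Lambda$ has $C_W$ within $q_2$ of $\gamma$, and the subsegments of $\gamma$ that stay farther than $q_2$ from $C_W$ lie in members of $\Lambda$. So one of the following holds.
\begin{itemize}
\item[(i)] More than $q$ walls crossed by $\gamma$ cross one member $Y\in\Lambda$.
\item[(ii)] Both endpoints of $\gamma$ are within $q+1+q_2$ of $C_W$, so that more than $q+2r_0$ walls crossed by $\gamma$ cross $C_W$.
\end{itemize}

Suppose that $\ov(N(U),K_\Lambda)\geq\ell$, and take for $\gamma$ the side of a bridge. In case (i) $U$ crosses $Y$. In case (ii) it crosses $C_W$ or a flat meeting $C_W$, by Lemma \ref{lem:carrier}, and such a flat lies in a member adjacent to $W$. In both cases $U$ crosses $K_\Lambda$.

Suppose now that $\ov(K_\Lambda,K_{\Lambda'})\geq\ell$ with $\Lambda\neq\Lambda'$. If a bridge has width at least $D$, it lies in a flat, hence in some $K_{\Lambda''}$. We then replace one of $\Lambda,\Lambda'$ by $\Lambda''$, keeping them distinct, and the bridge by one of its sides. So we may assume that there are geodesics $\gamma\subset K_\Lambda$ and $\gamma'\subset K_{\Lambda'}$ of length $\ell$ which are opposite sides of a rectangle of width less than $D$. At most one wall $W\in\cF$ has $C_W$ within $q_2$ of $\gamma\cup\gamma'$, and by symmetry we may assume that it is not in $\Lambda'$. Then $\gamma'$ lies in a member $Y'\in\Lambda'$. In case (i) we get $\ov(Y,Y')>q$. In case (ii) we get $\ov(N(W),Y')>q$, so $W\in\Lambda$ is adjacent to $Y'$. Both are impossible.
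\end{proof}

\subsection{Several families.}

Let $\omega=(\cF_1,\dots,\cF_k)$ be a tuple of disjoint sets of walls. We call their elements \emph{open}. Starting from $\cZ$, we apply Lemma \ref{lem:glue} to $\cF_1,\dots,\cF_k$ in this order. This partitions the flats and the open walls into classes, which we call \emph{clusters}. The \emph{hull} of a cluster is the convex hull of its flats and of the $C_W$ for its walls. The construction commutes with the action of $\Gamma$.

\begin{prop}\label{prop:clusters}
There is $q=q(k)$ such that the following holds if each $\cF_i$ is $q$-separated.
\begin{itemize}
\item[(K1)] Two open walls that cross are in the same cluster. So are a flat and an open wall that crosses it.
\item[(K2)] A path in the hull of a cluster that stays at distance more than $q$ from $C_W$, for all walls $W$ of the cluster, lies in a flat of the cluster and meets no other flat of the cluster.
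\item[(K3)] Let $Z$ be a flat and $V$ a wall in the same cluster. Let $\gamma$ be a geodesic from a vertex of $Z$ to its gate in $C_V$. If $d(\gamma,C_W)>q$ for every other wall $W$ of the cluster, then $Z$ meets $C_V$.
\end{itemize}
\end{prop}

\begin{proof}
Let $q$ be the constant obtained after $k$ applications of Lemma \ref{lem:glue}. Property (K1) holds by construction, and (K2) follows from (a) and (b) by induction on $k$.

We prove (K3) by induction as well. Let $Y$ be the hull of the cluster of $Z$ for $(\cF_1,\dots,\cF_{k-1})$. If $V\notin\cF_k$, then (b) shows that $\gamma$ lies in $Y$ and that $V$ belongs to this smaller cluster, so the induction hypothesis applies. If $V\in\cF_k$, then $V$ is adjacent to $Y$, since otherwise $\gamma$ could not reach $C_V$ by (b). So the gate lies in $Y$, and $\gamma\subset Y$. By (K2) for $Y$ we conclude that $\gamma\subset Z$.
\end{proof}

\section{A periodic percolation.}\label{sec:perc}

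In this section we construct a random tuple $\omega$, and we estimate how often the walls crossed by a geodesic fall in the same cluster.

\subsection{Colours and heights.}

There are finitely many $\Gamma$-orbits of pairs $(Z,W)$ such that $C_W$ meets $Z$. By Lemma \ref{lem:sep} we can therefore fix a finite index normal subgroup $\Gamma_1\subset\Gamma_0$ of $\Gamma$ such that, for every flat $Z$:
\begin{itemize}
\item[(C1)] two walls that cross $Z$ and are in the same $\Gamma_1$-orbit are in the same $A_Z$-orbit;
\item[(C2)] if $C_W$ meets $Z$ and a ladder of $Z$ contains a wall that does not cross $W$, then it contains a wall none of whose $\Gamma_1$-translates crosses $W$.
\end{itemize}
The $\Gamma_1$-orbits of walls are called \emph{colours}. Crossing walls have different colours. Let $k$ be the number of colours and $q=q(k)$. Let $B$ bound the number of walls $W$ such that $C_W$ comes within $2q+D+1$ of a given vertex.

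\medskip

Fix a vertex $o$. For a colour $\fu$, let $h_\fu(x)$ be the signed number of walls of colour $\fu$ crossed by a path from $o$ to $x$. For $\gamma\in\Gamma_1$ we have $h_\fu(\gamma x)=h_\fu(x)+\chi_\fu(\gamma)$, where $\chi_\fu:\Gamma_1\to\Zz$ is a homomorphism. Taking $x\in Z$ and using (C1), we see that:
\begin{equation}\label{eq:chi}
\begin{gathered}
\chi_\fu(\gamma)\neq0\text{ if $\gamma\in P_Z\cap\Gamma_1$ acts non-trivially on a ladder of $Z$}\\
\text{that contains a wall of colour $\fu$.}
\end{gathered}
\end{equation}
We say that $\fu$ is \emph{admissible} for a colour $\fc$ if no wall of colour $\fu$ crosses a wall of colour $\fc$. For instance $\fc$ is admissible for itself. If $W$ has colour $\fc$, then $h_\fu$ is constant on the negative side of $N(W)$, and we write $h_\fu(W)$ for its value.

\medskip

Let $L$ be an integer larger than $3q+2$, $2k_0$ and $2(D+1)B$. It will be chosen in Section \ref{sec:convex}. By Lemma \ref{lem:sep} there is a finite index normal subgroup $\Gamma_2\subset\Gamma_1$ of $\Gamma$ whose orbits of walls, called \emph{shades}, have the following two properties. Each shade is $L$-separated. If $W,W'$ have the same shade and $C_W,C_{W'}$ both meet a flat $Z$, then $W'\in(P_Z\cap\Gamma_1)W$.

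Let $p$ be a prime number, large with respect to all the previous choices. Two walls are \emph{twins} if they have the same shade and $h_\fu(W)\equiv h_\fu(W')$ modulo $p$ for every admissible $\fu$. This is an equivalence relation.

\begin{lem}\label{lem:twins}
If $W\neq W'$ are twins and $C_W,C_{W'}$ meet the same flat $Z$, then $d(N(W),N(W'))\geq p-2$.
\end{lem}

\begin{proof}
Write $W'=\gamma W$ with $\gamma\in P_Z\cap\Gamma_1$. More than $2k_0$ walls separate $C_W$ from $C_{W'}$, and they all cross $Z$. Three of them lie in one $A_Z$-orbit, which is a ladder by Lemma \ref{lem:ladder}. They separate $W$ from $\gamma W$, so $\gamma$ acts non-trivially on this ladder. By (C2) the ladder contains a wall of an admissible colour $\fu$. By \eqref{eq:chi} the integer $h_\fu(W')-h_\fu(W)=\chi_\fu(\gamma)$ is non-zero, and it is divisible by $p$.
\end{proof}

\subsection{Random open walls.}

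Consider variables in $\mathbb F_p$: one variable $a_{\mathfrak s}$ for each shade $\mathfrak s$, and one variable $\lambda_{\fc,\fu}$ for each colour $\fc$ and each $\fu$ admissible for $\fc$. The \emph{label} of a wall of colour $\fc$ and shade $\mathfrak s$ is
$$\ell(W)=a_{\mathfrak s}+\sum_\fu\lambda_{\fc,\fu}h_\fu(W).$$
An element $\gamma\in\Gamma_2$ changes the labels of all the walls of colour $\fc$ by the same amount $\sum_\fu\lambda_{\fc,\fu}\chi_\fu(\gamma)$. For each ladder of each flat $Z$ choose, $\Gamma_2$-equivariantly, an element of $P_Z\cap\Gamma_2$ acting non-trivially on it. We impose two conditions on the variables.
\begin{itemize}
\item[(L1)] Distinct walls of the same colour with $d(C_W,C_{W'})\leq L$ have different labels.
\item[(L2)] The element chosen for a ladder changes the label of each wall of the ladder.
\end{itemize}
These ask that finitely many linear forms do not vanish, and their number does not depend on $p$. Each form involves the variables of only one colour. The forms are non-zero for $p$ large: in (L1) the two shades differ, and in (L2) we use \eqref{eq:chi} with $\fu=\fc$. So for each colour the conditions hold for at least half of the values of its variables. They are unaffected if we add a constant to all the $a_{\mathfrak s}$ of one colour.

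\medskip

Choose the variables uniformly subject to (L1) and (L2). Number the colours, and let $\cF_i$ be the set of walls of the $i$-th colour with label $0$. The law $\mu_0$ of $\omega=(\cF_1,\dots,\cF_k)$ is finitely supported and $\Gamma_2$-invariant, and it has the following properties.
\begin{itemize}
\item[(O1)] Each $\cF_i$ is $L$-separated. In each ladder the open walls form a periodic set of density $1/p$.
\item[(O2)] Each wall is open with probability $1/p$, independently for walls of different colours.
\item[(O3)] Given that a wall $U$ is open, its twins are open, and any other wall is open with probability at most $2/p$.
\end{itemize}
Indeed, by (L2) a ladder splits into finitely many sequences along which the labels form a non-constant arithmetic progression. For (O3), the labels of two walls which are not twins are independent linear forms, and for walls of the same colour the conditioning costs a factor at most $2$.

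Let $\mu$ be the average of the translates of $\mu_0$ over $\Gamma/\Gamma_2$, and let $\Omega$ be its support. The measure $\mu$ is $\Gamma$-invariant and still satisfies (O1) and (O2). We write $\sim$ for the relation of being in the same cluster, which for a wall includes being open, and we define, for $\mu$:
\begin{gather*}
\kappa(W,W')=p^2\Prob(W\sim W'),\qquad \kappa(W,Z)=p\Prob(W\sim Z),\\
\kappa(Z,Z')=\Prob(Z\sim Z').
\end{gather*}
From (K1), (O2) and (C1) we obtain the following.

\begin{lem}\label{lem:exact}
We have $\kappa(W,W)=p$ and $\kappa(Z,Z)=1$. Moreover $\kappa(W,Z)\leq1$, with equality if $W$ crosses $Z$. Finally $\kappa(W,W')=1$ if $W$ and $W'$ cross, or if they cross a flat $Z$ and lie in different $A_Z$-orbits.
\end{lem}

\subsection{Estimates along geodesics.}

\begin{prop}\label{prop:row}
Let $\sigma$ be a geodesic crossing the walls $W_1,\dots,W_n$. For every wall $U$,
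$$\sum_{j=1}^n\kappa(U,W_j)\leq5n+2p.$$
\end{prop}

\begin{proof}
It is enough to prove the inequality for $\mu_0$ and all $U$ and $\sigma$. The sum is $p$ times the expected number of walls $W_j$ in the cluster of $U$, given that $U$ is open. By (O3) the walls that are not twins of $U$ contribute at most $2n$.

Let $J$ be the set of twins of $U$ crossed by $\sigma$. It has at most $n/L+1$ elements. Call $W\in J$ \emph{crowded} if it is in the cluster of $U$, and if another wall $W'\in J$ of this cluster is crossed within the next $p/2$ edges. At most $2n/p+1$ walls of $J$ are in the cluster without being crowded.

After crossing $W\in J$, the distance from $\sigma$ to $C_W$ is non-decreasing. Let $z_1$ be the first vertex where it equals $q+1$. If there is none, $W$ is never crowded. Let $S_W$ consist of $z_1$ and of the last vertex of $\sigma\cap Z$ for each flat $Z$ containing $z_1$. This set has at most $D+1$ elements and does not depend on $\omega$. We claim that if $W$ is crowded, then some open wall $V$ which is not a twin of $U$ has $d(S_W,C_V)\leq2q+1$.

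Suppose not. The part of $\sigma$ from $W$ to $W'$ contains $z_1$ and lies in the hull of the cluster. Twins are $L$-separated, so $W$ is the only open wall $V$ with $d(z_1,C_V)\leq2q+1$. By (K2) the vertex $z_1$ lies in a flat $Z$ of the cluster, and by (K3) this flat meets $C_W$. Let $z_2$ be the last vertex of $\sigma\cap Z$. If $W'$ is crossed before $z_2$, then $Z$ meets $C_{W'}$, against Lemma \ref{lem:twins}. Otherwise the edge following $z_2$ lies in the hull but not in $Z$. By (K2) it is within $q$ of $C_V$ for a wall $V$ of the cluster, and $V\neq W$. By assumption $V$ is a twin of $U$, and no other open wall $V'$ has $d(z_2,C_{V'})\leq 2q+1$. By (K3) the flat $Z$ meets $C_V$. But $d(N(W),N(V))\leq p/2+q+r_0+2<p-2$, again against Lemma \ref{lem:twins}. This proves the claim.

By (O3), a given $W\in J$ is thus crowded with conditional probability at most $2(D+1)B/p$. The twins contribute at most
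$$2n+p+2(D+1)B\,(n/L+1)\leq3n+2p.\qedhere$$
\end{proof}

\begin{defn}
A vertex $z$ of a geodesic $\sigma$ is a \emph{cut point} unless $\sigma$ extends for $D+1$ edges on both sides of $z$, and these $2D+2$ edges lie in one flat.
\end{defn}

\begin{prop}\label{prop:cut}
Let $z$ be a cut point of $\sigma$. Let $\mathcal W^-$ and $\mathcal W^+$ be the sets of walls crossed by two subsegments of length at most $n$, respectively before and after $z$. Let $Z^-$ and $Z^+$ be flats containing $D+1$ edges of $\sigma$, respectively before and after $z$. Then
\begin{gather*}
\sum_{W\in\mathcal W^-}\sum_{W'\in\mathcal W^+}\kappa(W,W')\leq Bk\Big(\frac nL+1\Big)(5n+2p),\\
\sum_{W\in\mathcal W^\pm}\kappa(W,Z^\mp)\leq\frac{B(5n+2p)}p,\qquad\kappa(Z^-,Z^+)\leq\frac Bp .
\end{gather*}
Each inequality holds whenever the objects in it exist.
\end{prop}

\begin{proof}
Suppose that a cluster contains one of these objects on each side of $z$. Then it contains a wall $V$ with $d(z,C_V)\leq q+D+1$. This is clear if one of the two objects is a wall crossed within $D+1$ edges of $z$. Otherwise the hull contains the $2D+2$ edges around $z$, and we apply (K2).

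There are at most $B$ candidates for $V$, and each is open with probability $1/p$. This gives the last inequality. Let $X_V^\pm$ be the number of walls $W\in\mathcal W^\pm$ with $W\sim V$. By Proposition \ref{prop:row} its expectation is at most $(5n+2p)/p^2$, which gives the second inequality. By (O1) we always have $X_V^-\leq k(n/L+1)$. The first sum is at most $p^2$ times the expectation of $\sum_VX_V^-X_V^+$, and we conclude.
\end{proof}

\section{Nearly geodesic maps.}\label{sec:convex}

In this section we integrate $\kappa$ to a representation and prove Theorem \ref{thm:intro}. The parameters are chosen in the following order: two universal integers $m$ and $N$, then $L$ and $p$, then a small number $t>0$, and last a finite index subgroup $\Gamma_3$.

We write $s=2t^2$ and $a=(1-(p-1)t^2)^{1/2}$. We take $t$ small enough that $ps\leq1/40$, that $s\leq1/L$, and that there is an even integer $n_0\geq4k_0+2D+2$ with $1/31\leq sn_0\leq1/30$. One more smallness condition appears in Lemma \ref{lem:horo}. Let $r_1=mNn_0$.

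\subsection{The representation.}

The set $\Omega$ is finite, so a finite index subgroup of $\Gamma$ fixes all its elements. In this subgroup, the stabilizer of a cluster has finitely many orbits of walls and flats in the cluster. By (K2) it acts cocompactly on the hull, so it is separable by Theorem \ref{thm:sep}. There are finitely many orbits of pairs of walls or flats at distance at most $r_1$. Hence there is a finite index normal subgroup $\Gamma_3\subset\Gamma_2$ of $\Gamma$, fixing $\Omega$ pointwise, such that:
\begin{itemize}
\item[-] distinct walls at distance at most $r_1$ are in different $\Gamma_3$-orbits;
\item[-] for every $\omega\in\Omega$, two distinct clusters containing objects at distance at most $r_1$ are in different $\Gamma_3$-orbits.
\end{itemize}

For $\omega\in\Omega$ let $F_\omega$ be the Euclidean space with orthonormal basis the $\Gamma_3$-orbits of clusters of $\omega$. Let $F=\bigoplus_\omega F_\omega$, where the scalar product of $F_\omega$ is weighted by $\mu(\omega)$. Define $f_W\in F$ by giving its component in $F_\omega$: it is $p$ times the basis vector of the cluster of $W$ if $W$ is open, and zero otherwise. Define $\varphi_Z\in F$ by taking the basis vector of the cluster of $Z$ in each $F_\omega$. For walls and flats at distance at most $r_1$,
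$$\langle f_W,f_{W'}\rangle=\kappa(W,W'),\quad\langle f_W,\varphi_Z\rangle=\kappa(W,Z),\quad\langle\varphi_Z,\varphi_{Z'}\rangle=\kappa(Z,Z').$$
The values listed in Lemma \ref{lem:exact} hold at any distance, since the objects there are in the same cluster as soon as the walls involved are open.

\medskip

Let $E$ be the Euclidean space with one unit vector $e_H$ for each $\Gamma_3$-orbit of oriented walls $H$. Reversing the orientation changes its sign, and vectors coming from different orbits of walls are orthogonal. Consider the Lorentzian space
$$\R e_0\oplus F\oplus E,\qquad\langle e_0,e_0\rangle=-1,$$
and the associated hyperbolic space, which contains $e_0$. The group $\Gamma$ acts on it by a representation $\pi$ that fixes $e_0$ and factors through $\Gamma/\Gamma_3$. Set
$$m_W=e_0+f_W,\qquad\xi_Z=e_0+\varphi_Z .$$
The vector $\xi_Z$ is isotropic. For an oriented wall $H$ with underlying wall $W$, the vector $n_H=ae_H+tm_W$ is a unit spacelike vector. Writing $r_v$ for the reflection in $v^\perp$, define
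$$\T_H=r_{n_H}r_{e_H}.$$
Reversing the orientation inverts $\T_H$, and
\begin{equation}\label{eq:step}
\T_Hv=v-s\langle v,m_W\rangle m_W-2at\langle v,m_W\rangle e_H\quad\text{if }v\perp e_H .
\end{equation}

If $W$ and $W'$ cross, the Gauss equation \eqref{eq:gauss} holds and says that $m_W\perp m_{W'}$. The two transformations are then supported on orthogonal planes, and they commute. As $X$ is simply connected, the product $\T(\sigma)=\T_{H_1}\cdots\T_{H_n}$ over the oriented walls crossed by a path $\sigma$ depends only on its endpoints $x,y$. We also denote it by $\T(x,y)$. Since $\pi(\gamma)\T(x,y)\pi(\gamma)^{-1}=\T(\gamma x,\gamma y)$, the formulas
$$\rho(\gamma)=\T(o,\gamma o)\pi(\gamma),\qquad u(x)=\T(o,x)e_0$$
define a representation $\rho$ and a $\rho$-equivariant map $u$. We write
$$\ch(\sigma)=-\langle e_0,\T(\sigma)e_0\rangle=\cosh d(u(x),u(y)).$$
Operator norms refer to the Euclidean structure determined by $e_0$, so that $\|\T(\sigma)\|\leq2\ch(\sigma)$.

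\subsection{Flats lie in horospheres.}

Let $\Pi_Z$ be the operator $v\mapsto-\langle v,\xi_Z\rangle\xi_Z$. It has norm $2$.

\begin{lem}\label{lem:horo}
For $t$ small enough, independently of $\Gamma_3$, the following holds for every geodesic $\sigma$ of length $n$ in a flat $Z$. The transformation $\T(\sigma)$ fixes $\xi_Z$, and
$$\|\T(\sigma)-\ch(\sigma)\Pi_Z\|\leq7\sqrt{\ch(\sigma)}.$$
If $n\geq4k_0+2$, then $\ch(\sigma)\geq1+sn/2$.
\end{lem}

\begin{proof}
Write $\xi=\xi_Z$. For a wall $W$ crossing $Z$ let $g_W=f_W-\varphi_Z$, so that $m_W=\xi+g_W$. By Lemma \ref{lem:exact} we have $g_W\perp\xi$ and $|g_W|^2=p-1$, and $g_W\perp g_{W'}$ for walls in different $A_Z$-orbits. In particular $\T(\sigma)$ fixes $\xi$. Hence
$$\T(\sigma)e_0=e_0+v+\tfrac12|v|^2\xi,\qquad\ch(\sigma)=1+\tfrac12|v|^2,$$
for some $v$ orthogonal to $e_0$ and $\xi$. So $\T(\sigma)$ is an isometry fixing $e_0$ and $\xi$, followed by the unipotent map
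$$w\mapsto w-\langle w,\xi\rangle v+\big(\langle w,v\rangle-\tfrac12|v|^2\langle w,\xi\rangle\big)\xi .$$
This gives $\|\T(\sigma)-\ch(\sigma)\Pi_Z\|\leq3+2\sqrt2|v|\leq7\sqrt{\ch(\sigma)}$.

\medskip

Consider a ladder of $Z$. Index its walls by $\Zz$ so that $\sigma$ crosses $W_1,\dots,W_l$ in this order, with orientations $H_1,\dots,H_l$, and write $g_i=g_{W_i}$. Every open wall of the ladder is in the cluster of $Z$. So by (O1) the sequence $(g_i)$ is periodic and has \emph{mean exactly zero}. Let $(Y_i)$ be the periodic sequence of mean zero such that $Y_i-Y_{i-1}=g_i$. An element of $A_Z$ shifts both sequences by one step, so $|Y_i|$ is constant, which gives $\langle Y_i,g_i\rangle=(p-1)/2$. This constant is bounded in terms of $p$ and of the periods in (O1) only.

Let $e$ be the sum of the distinct vectors among $e_{H_1},\dots,e_{H_l}$. The walls of a ladder are all crossed in the same direction for the invariant co-orientation. So $\langle e,e_{H_i}\rangle=1$ for all $i$, and $|e|^2\leq l$. Set $w_i=e-(2t/a)Y_i$. Then
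$$\langle r_{e_{H_i}}w_i,n_{H_i}\rangle=-a-\frac{t^2(p-1)}a=-\frac1a,$$
and therefore
$$\T_{H_i}w_i=w_i+\frac{2t}am_{W_i}=w_{i-1}+\frac{2t}a\xi .$$
The walls crossing $Z$ outside this ladder have other colours by (C1), and their transformations fix all the $w_i$.

Let $w$ and $w'$ be the sums, over all ladders, of the vectors $w_0$ and $w_l$. Let $n'$ be the number of walls crossed by $\sigma$ that lie in ladders. Lemma \ref{lem:ladder} gives $n'\geq n-2k_0$, and we have shown that $\T(\sigma)w'=w+(2tn'/a)\xi$. Pairing with $\T(\sigma)e_0$ gives $\langle v,w\rangle=2tn'/a$. For $t$ small enough, $|w|^2\leq n'+1$. Hence
$$\ch(\sigma)-1=\tfrac12|v|^2\geq\frac{s\,n'^2}{n'+1}\geq s(n-2k_0-1),$$
which is at least $sn/2$ when $n\geq4k_0+2$.
\end{proof}

\subsection{Segments of bounded length.}

In the next lemma $C(M)$ denotes constants that depend only on $M$. We write $\beta(v,\sigma,v')=-\langle v,\T(\sigma)v'\rangle$.

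\begin{lem}\label{lem:short}
Let $\sigma'$ be a subsegment of a geodesic $\sigma$, of length $n\leq Mn_0\leq r_1$. Then $\ch(\sigma')\leq C(M)$, and $\ch(\sigma')\geq1+sn/2$ if $n\leq n_0$.

Let $v$ be $e_0$, or $\xi_Z$ for a flat $Z$ containing the $D+1$ edges of $\sigma$ that precede $\sigma'$. Let $v'$ be $e_0$, or $\xi_{Z'}$ for a flat $Z'$ containing the $D+1$ edges that follow $\sigma'$. If a cut point of $\sigma$ divides $\sigma'$ into two possibly empty parts $\sigma_-$ and $\sigma_+$, then
$$\big|\beta(v,\sigma',v')-\beta(v,\sigma_-,e_0)\,\beta(e_0,\sigma_+,v')\big|\leq C(M)\frac{Bk}L .$$
\end{lem}

\begin{proof}
Let $H_1,\dots,H_n$ be the oriented walls crossed by $\sigma'$, with underlying walls $W_j$. The vectors $e_{H_j}$ are pairwise orthogonal, so \eqref{eq:step} applies at each step. For every $i$ it gives
$$\T_{H_{i+1}}\cdots\T_{H_n}v'=v'+\sum_{j>i}c_j\,(s\,m_{W_j}+2at\,e_{H_j}),$$
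where
$$c_j=-\langle m_{W_j},v'\rangle+s\sum_{l>j}\big(1-\kappa(W_j,W_l)\big)c_l .$$
The first term lies in $[0,1]$ by Lemma \ref{lem:exact}. By Proposition \ref{prop:row}, the sum of $s|1-\kappa(W_j,W_l)|$ over $n_0$ consecutive indices $l$ is at most $s(6n_0+2p)\leq1/4$. By induction on blocks of $n_0$ indices, starting from the end, we get $|c_j|\leq(4/3)^M$.

For $v'=e_0$ we have $\ch(\sigma')=1+s\sum c_j\leq C(M)$. If moreover $n\leq n_0$, then $c_j\geq1-\frac14\cdot\frac43=\frac23$, which gives the lower bound.

For the last statement we write $\beta(v,\sigma',v')=-\langle\T(\sigma_-)^{-1}v,\T(\sigma_+)v'\rangle$, and expand both vectors as above. Their components in $E$ are orthogonal. Their coefficients on $e_0$ are $\beta(v,\sigma_-,e_0)$ and $\beta(e_0,\sigma_+,v')$. The difference to be estimated is therefore the scalar product of their components in $F$. These components are combinations of the $sf_{W_j}$, and possibly of $\varphi_Z$ or $\varphi_{Z'}$, with coefficients bounded by $(4/3)^M$. By Proposition \ref{prop:cut} the scalar product is at most
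$$C(M)\Big(Bk\Big(\frac{sn}L+s\Big)(5sn+2sp)+\frac Bp(5sn+2sp)+\frac Bp\Big).$$
We conclude since $sn\leq M$, $sp\leq1$, $s\leq1/L$ and $p\geq L$.
\end{proof}

\subsection{Convexity of Busemann functions.}

We divide any geodesic $\sigma$ at cut points into subsegments, called \emph{atoms}, such that:
\begin{itemize}
\item[-] each atom has length at most $n_0$ or lies in a flat;
\item[-] of two consecutive atoms, neither of which is the last one, at least one has length at least $n_0/2$.
\end{itemize}
To do so, suppose that we have reached a cut point $z$ and that more than $n_0$ edges remain. If there is a cut point between $n_0/2$ and $n_0$ steps further, we go to it. Otherwise (Z1) shows that all the vertices in this range lie in one flat $Z$, together with the $D+1$ edges on each side, and that both endpoints of $\sigma\cap Z$ are cut points. We go to the first endpoint if it comes after $z$, and then to the second one.

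By Lemmas \ref{lem:horo} and \ref{lem:short}, an atom $\tau$ of length $n$ satisfies
\begin{equation}\label{eq:atom}
\ch(\tau)\geq1+sn/2 .
\end{equation}
In particular $\ch(\tau)\geq1.005$ if $n\geq n_0/2$.

\begin{prop}\label{prop:mult}
Given $m$, if $N$ is large enough and then $L$ is large enough, any union $\sigma'$ of consecutive atoms $\tau_1,\dots,\tau_j$ with $j\leq m$ satisfies
$$\frac12\prod_i\ch(\tau_i)\leq\ch(\sigma')\leq2\prod_i\ch(\tau_i).$$
\end{prop}

\begin{proof}
Call an atom \emph{long} if its length exceeds $Nn_0$. A long atom $\tau$ lies in a flat $Z$ and has $\ch(\tau)\geq N/62$. In the product $\T(\tau_1)\cdots\T(\tau_j)$, replace each such factor by $\ch(\tau)\Pi_Z$. Every factor, old or new, has norm at most $2\ch(\tau_i)$. So by Lemma \ref{lem:horo} the product changes by at most
$$7m2^m(62/N)^{1/2}\prod_i\ch(\tau_i).$$
We choose $N$ so that the coefficient is less than $1/4$.

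After this replacement, $\ch(\sigma')$ becomes the product of the numbers $\ch(\tau)$ for the long atoms, and of the numbers $\beta(v,\sigma'',v')$. Here $\sigma''$ runs over the possibly empty segments into which the long atoms divide the rest of $\sigma'$, and $v,v'$ are the vectors $\xi_Z$ of the neighboring long atoms, or $e_0$ at the ends of $\sigma'$. Each $\sigma''$ has length at most $mNn_0=r_1$. Apply Lemma \ref{lem:short} at its two endpoints, and then at the cut points between its atoms. We find that $\beta(v,\sigma'',v')$ differs by at most $C(m,N)Bk/L$ from the product of the $\ch(\tau_i)$ over the atoms of $\sigma''$, and this product is at least $1$. The numbers $B$ and $k$ do not depend on $L$, so the result follows for $L$ large.
\end{proof}

Fix $m_0$ such that $\frac12(1.005)^{(m_0-2)/2}\geq10^4$, let $m=4m_0$, and choose all the parameters accordingly. We group the atoms of $\sigma$ into consecutive \emph{pieces} made of between $m_0$ and $2m_0$ atoms. If there are fewer than $m_0$ atoms, we take a single piece. Let $y_0,\dots,y_l$ be the images by $u$ of the endpoints of the pieces, and let $x_i=\cosh d(y_{i-1},y_i)$.

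\begin{thm}\label{thm:convex}
If $l\geq2$, then $x_i\geq10^4$ for all $i$. Let $h=-\langle\zeta,\cdot\rangle$, where $\zeta$ is a future-pointing isotropic or timelike vector. Then for $0<i<l$,
\begin{equation}\label{eq:convex}
\frac{h(y_{i-1})}{x_i}+\frac{h(y_{i+1})}{x_{i+1}}\geq\frac{h(y_i)}{16}.
\end{equation}
\end{thm}

For isotropic $\zeta$ the function $h$ is the exponential of a Busemann function. For $\zeta$ in the hyperbolic space it is the hyperbolic cosine of the distance to $\zeta$.

\begin{proof}
The bound on $x_i$ follows from \eqref{eq:atom} and Proposition \ref{prop:mult}. The same proposition gives $\cosh d(y_{i-1},y_{i+1})\geq x_ix_{i+1}/8$. So the vector $w=y_{i-1}/x_i+y_{i+1}/x_{i+1}$ satisfies $-\langle w,y_i\rangle=2$ and $-\langle w,w\rangle\geq1/4$. Hence $w=2y_i+w^\perp$ with $w^\perp\perp y_i$ and $|w^\perp|\leq2-1/16$. It follows that $h(w)\geq h(y_i)/16$.
\end{proof}

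As in \cite{Dav}, this local convexity has global consequences.

\begin{cor}\label{cor:global}
We have $\cosh d(y_0,y_l)\geq\prod_i(x_i/32)$, and each $y_i$ lies within a universal distance of the segment $[y_0,y_l]$.
\end{cor}

\begin{proof}
Assume that $l\geq2$ and let $h=\cosh d(y_0,\cdot)$. If $h(y_{i-1})\leq h(y_i)$, then \eqref{eq:convex} gives
$$h(y_{i+1})\geq x_{i+1}\,h(y_i)/32\geq h(y_i).$$
By induction this holds for all $i$, which proves the first statement.

Let $0<i<l$. By the law of cosines, the same inequality shows that the angle at $y_i$ between $y_0$ and $y_{i+1}$ is at least $1/4$. For the reversed sequence we get $\cosh d(y_l,y_i)\geq x_{i+1}\cosh d(y_l,y_{i+1})/32$. By the law of sines, the angle at $y_i$ between $y_{i+1}$ and $y_l$ is then acute with sine at most $32/10^4$. So the angle at $y_i$ between $y_0$ and $y_l$ is at least $1/5$, and the second statement follows.
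\end{proof}

\subsection{Geometric finiteness.}

\begin{thm}\label{thm:main}
After adding to $\rho$ the regular representation of $\Gamma/\Gamma_3$, we obtain a faithful representation into some $\Isom(\Hh^n)$. Its image is discrete and geometrically finite, and its maximal parabolic subgroups are the groups $\rho(P_Z)$.
\end{thm}

\begin{proof}
Let $\sigma$ be a geodesic from $x$ to $y$. By Corollary \ref{cor:global}, $d(u(x),u(y))$ grows at least linearly in the number of atoms of $\sigma$. By Proposition \ref{prop:mult} and \eqref{eq:atom}, it also tends to infinity with the length of the longest atom. So $u$ is proper, and $\rho$ has discrete image and finite kernel. Since $\Gamma_3$ is torsion-free, adding the regular representation of $\Gamma/\Gamma_3$ makes $\rho$ faithful.

\medskip

By Lemma \ref{lem:horo} the isotropic vector $\zeta_Z=\T(o,x)\xi_Z$ does not depend on the vertex $x\in Z$. It is fixed by $\rho(P_Z)$, and $u(Z)$ lies in a horosphere centered at $\zeta_Z$. So $\rho(P_Z)$ is a parabolic group.

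Conversely, an element $\gamma$ of infinite order that lies in no $P_Z$ has positive translation length for the relative word metric \cite{Osi06}. Atoms have bounded diameter for this metric. So the number of atoms between $o$ and $\gamma^jo$ grows linearly in $j$, and $\rho(\gamma)$ is loxodromic. Every maximal parabolic subgroup therefore contains some $\rho(P_Z)$. It is virtually abelian and the peripheral subgroups are almost malnormal, so it equals $\rho(P_Z)$.

\medskip

By Corollary \ref{cor:global}, the segment $[u(x),u(y)]$ lies within bounded distance of the broken geodesic through $y_0,\dots,y_l$. Each piece has at most $2m_0$ atoms, so the segment also lies within bounded distance of the broken geodesic through the images of the endpoints of the atoms. Each side of the latter has bounded length or joins two points of some $u(Z)$. The convex hull of a subset of $\Hh^n$ lies within bounded distance of the segments joining its points. Hence there is $R$ such that the $1$-neighborhood of the convex hull of the limit set is contained in the $R$-neighborhood of
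$$\rho(\Gamma)u(o)\ \cup\ \bigcup_{Z\in\cZ}\operatorname{Hull}(u(Z)).$$

Put $\zeta_Z$ at infinity in the upper half-space model, with $u(Z)$ at height $1$. By Bieberbach's theorem $\rho(P_Z)$ acts cocompactly on an affine subspace $A$ of dimension $r\geq1$, and $u(Z)$ is at bounded horizontal distance from $A$. The $R$-neighborhood of $\operatorname{Hull}(u(Z))$ consists of points of height $y\geq e^{-R}$ whose horizontal distance to $A$ is at most a constant times $y$. Its volume modulo $\rho(P_Z)$ is thus at most a constant times $\int_{e^{-R}}^\infty y^{-r-1}dy<\infty$.

There are finitely many orbits of flats, so the $1$-neighborhood of the convex core has finite volume. The finite subgroups of $\Gamma$ have bounded order. These two facts form condition (GF5) of Bowditch \cite{Bow93}, so $\rho(\Gamma)$ is geometrically finite.
\end{proof}

\section{Applications.}\label{sec:appl}

\subsection{Special groups.}

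\begin{cor}\label{cor:special}
Let $\Gamma$ act geometrically and virtually specially on a CAT(0) cube complex. The following are equivalent:
\begin{itemize}
\item[(i)] $\Gamma$ is isomorphic to a geometrically finite subgroup of some $\Isom(\Hh^n)$;
\item[(ii)] $\Gamma$ is isomorphic to a discrete subgroup of some $\Isom(\Hh^n)$;
\item[(iii)] $\Gamma$ does not contain $F_2\times\Zz$.
\end{itemize}
\end{cor}

\begin{proof}
Clearly (i) implies (ii). In a discrete group, the centralizer of an element of infinite order preserves its fixed points at infinity, so it is virtually abelian. Hence (ii) implies (iii). Genevois proved that a virtually cocompact special group without $F_2\times\Zz$ is hyperbolic relative to virtually abelian subgroups \cite{Gen21}. We discard the finite ones and apply Theorem \ref{thm:main}.
\end{proof}

This applies to the action of a finitely generated right-angled Coxeter group on its Davis complex \cite{HW08}. The generators do not act as hyperplane reflections in general.

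\subsection{Limit groups.}

\begin{cor}\label{cor:limit}
Every limit group is isomorphic to a geometrically finite subgroup of some $\Isom(\Hh^n)$.
\end{cor}

\begin{proof}
A limit group embeds in a group $G_j$ obtained from a finitely generated free group $G_0$ by a sequence of extensions $G_{i+1}=G_i*_{C}(C\times\Zz)$, where $C$ is the centralizer of a non-trivial element of $G_i$ \cite{KM98}. Each $G_i$ is hyperbolic relative to its maximal non-cyclic abelian subgroups, and its finitely generated subgroups are relatively quasiconvex \cite{Dah03}.

We check by induction that $G_i$ is the fundamental group of a compact non-positively curved cube complex $M_i$. The subgroup $C$ is peripheral, or maximal cyclic and generated by a hyperbolic element. In both cases it is full and relatively quasiconvex. By \cite{SW15} it is represented by a local isometry $Y\to M_i$ with $Y$ compact. Let $Q$ be a circle with a segment attached, and let $v$ be the free end of the segment. Gluing $Y\times Q$ to $M_i$ along $Y\times\{v\}$ gives $M_{i+1}$.

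By Theorem \ref{thm:main}, $G_j$ is isomorphic to a geometrically finite group whose maximal parabolic subgroups are its peripheral subgroups. Its relatively quasiconvex subgroups are then geometrically finite \cite{Hru10}.
\end{proof}

\end{document}
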